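\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\def\R{\mathbb{R}}\def\T{\mathbb{T}}\def\N{\mathbb{N}}\def\H{\mathbb{H}}
\def\P{\mathbb{P}}\def\Q{\mathbb{Q}}\def\E{\mathbb{E}}
\def\Pt{\widetilde{\mathbb{P}}}
\def\Ec{\mathcal{E}}\def\Ic{\mathcal{I}}\def\Rc{\mathcal{R}}\def\Xc{\mathcal{X}}\def\Dc{\mathcal{D}}
\def\Gs{\mathsf{G}}\def\Ls{\mathsf{L}}\def\ds{\mathsf{d}}
\def\1{\mathbf{1}}\def\eps{\varepsilon}\def\dd{\,\mathrm{d}}
\def\Bb{\overline B}\def\fb{\bar f}\def\rh{\hat r}
\newcommand{\step}[2]{\medskip\noindent\textbf{Step #1 (#2).}}

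\title{Large deviations from the inhomogeneous Boltzmann equation\\ with moderate interactions and arbitrary time horizon}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the large deviations of a gas of $n$ particles in dimension $d\ge2$. The particles move freely on the torus and collide at random when their distance is of order $\eps_n$. The range $\eps_n$ tends to zero, so the limiting collision operator is local. We only require $n\eps_n^{d-1}\to\infty$, which allows every scale above the Boltzmann--Grad one.

On an arbitrary finite time interval, we prove the large deviation upper bound for all closed sets. The rate function is the one predicted by Rezakhanlou and Bouchet, with the energy correction known from the homogeneous theory. It is defined on paths of finite entropy and energy, including those with infinitely many collisions per unit mass.

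We then prove the matching lower bound at every path that satisfies a quadratic integrability condition. The path need not be small, smooth or bounded, and no uniqueness is assumed. To our knowledge, this is the first proof of the predicted rate for the local Boltzmann equation in dimension $d\ge2$ beyond short times.
\end{abstract}

\noindent{\bf MSC2020.} 60F10, 60K35, 82C40, 35Q20.

\section{Introduction}

The Boltzmann equation is a law of large numbers for a dilute gas. This view goes back to Kac \cite{Kac} for spatially homogeneous random collisions, and to Lanford \cite{Lanford} for hard spheres over a short time. Deng, Hani and Ma \cite{DHM} extended Lanford's theorem to the lifespan of a regular solution, and a recent preprint \cite{OAIfluct} obtains the Gaussian fluctuations on such intervals. For random collisions with a vanishing range, Rezakhanlou \cite{Rez04} proved convergence to the Boltzmann equation in a regime which, in our notation, reads $n\eps_n^{2d}\gtrsim1$. Erbar and He \cite{EH} studied the corresponding localization limit for the delocalized equation.

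\medskip
These results do not give the exponentially small probability that the gas follows another evolution. There is a precise prediction for it, due to Rezakhanlou \cite{Rez98} and Bouchet \cite{Bouchet}: the cost of a path should be computed as if collisions formed a Poisson process with Boltzmann's intensity. This is much stronger than molecular chaos, because the product form of the intensity must survive conditioning on an event of probability $e^{-Cn}$.

\medskip
One line of work concerns the homogeneous gas. L\'eonard \cite{Leonard} proved an upper bound. Heydecker \cite{Heydecker} and Basile, Benedetto, Bertini, Caglioti and Orrieri \cite{BBBO,BBBC} proved lower bounds on restricted classes of paths. The papers \cite{Heydecker,BBBC} also show that paths which gain energy have an additional cost.

\medskip
Much less is known when the density depends on the position. Rezakhanlou \cite{Rez98} treated a stochastic gas in one space dimension with finitely many velocities. In dimension $d\ge2$, the only theorem we know is that of Bodineau, Gallagher, Saint-Raymond and Simonella \cite{BGSS} for hard spheres. It holds for a short time, and it identifies the rate on a set of regular solutions of biased Boltzmann equations.

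\medskip
Our aim is to prove the prediction \emph{in any dimension $d\geq2$ and on any time interval} for the inhomogeneous Kac gas. In this model $n$ particles move in straight lines on $\T^d$, and the pair $\{i,j\}$ collides with parameter $\omega$ at rate
\[
\frac1n\,V_n(x^i_t-x^j_t)\,B(v^i_t-v^j_t,\omega)\dd\omega,\qquad V_n(x)=\eps_n^{-d}V(x/\eps_n).
\]
We assume $\eps_n\to0$ and $n\eps_n^{d-1}\to\infty$. The second condition says that two particles which meet collide with small probability. The number $n\eps_n^d$ of particles within range may diverge, stay bounded or vanish.

\medskip
There are two difficulties. First, the collision intensity is quadratic in the density at the microscopic scale $\eps_n$, and the dynamics has no diffusion to smooth it. Second, the entropy bounds the density only in $L\log L$. It therefore does not control the number of collisions, and a small dense cluster might in principle affect the rest of the gas.

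\medskip
Our treatment of the first difficulty has a parallel in the work of Djete \cite{Djete}, who studies moderately interacting diffusions in mean field games. There, the local field felt by a particle is never compared with a solution of the limit equation. Instead, one uses a regularity which comes from the uncontrolled motion and holds \emph{uniformly over all controls}. It shows that the joint empirical law of the state and the local field converges to a law under which the field is a function of the state. Such uniformity is what large deviations require, since conditioning on a rare event acts as a control. In \cite{Djete} the regularity is a parabolic H\"older estimate on finite marginals, which has no analogue here. We use velocity averaging \cite{GLPS}. The counterpart of uniformity over controls is uniformity over \emph{all subsets of particles} (Proposition \ref{prop:field} and Lemma \ref{lem:ident}). This is a cut norm estimate for the sparse graph of encounters, in the spirit of \cite{GV}.

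For the second difficulty we prove that a particle which has not yet collided is hit at a bounded rate, whatever the other particles do (Lemma \ref{lem:isolation}). This lemma and its time reversal show that long flights almost always begin and end at collisions between long flights. The general scheme of superexponential estimates followed by tilting is that of Kipnis, Olla and Varadhan \cite{KOV}.

\medskip
The results are as follows.

\medskip\noindent\textbf{(i) Upper bound.} It holds for all closed sets of paths, with a rate function defined through mild solutions in the sense of DiPerna and Lions \cite{DL}.

\medskip\noindent\textbf{(ii) Lower bound.} It holds with the same rate function on an explicit class $\Rc$, which contains every path of densities with a Gaussian upper bound. The probability of following a path of $\Rc$ is thus determined at the exponential scale.

\medskip\noindent\textbf{(iii) Exponential concentration.} As long as the Boltzmann equation has a solution with a bounded local third moment, any deviation from it is exponentially unlikely.

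\medskip
The results have two limitations. We do not prove the lower bound outside $\Rc$; the homogeneous lower bounds quoted above are also restricted. Moreover, our collisions are random, so the theorems do not contain those of \cite{BGSS} and say nothing about deterministic hard spheres.

\medskip
Section \ref{sec:main} defines the rate function and the particle system and states the results. Section \ref{sec:proofs} contains the superexponential estimates, the upper bound and the lower bound, in this order. Three deterministic lemmas are proved in the appendix.

\medskip
{\bf\large Notations}. $(i)$ We set $E:=\T^d\times\R^d$, $\Xc:=[0,T]\times\T^d\times\R^d\times\R^d\times\mathbb S^{d-1}$ and $\langle v\rangle:=(1+|v|^2)^{1/2}$. The space $\mathcal P(E)$ carries the bounded Lipschitz distance $\ds$, and $\Dc:=D([0,T];\mathcal P(E))$ the Skorokhod topology. We identify measures with their densities. We write $\|\cdot\|$ for the $L^1$ or total variation norm, $H(\cdot|\cdot)$ for relative entropy, and $\Ec(\mu):=\int|v|^2\dd\mu$.

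\noindent$(ii)$ We put $v':=v-((v-v_*)\cdot\omega)\omega$ and $v_*':=v_*+((v-v_*)\cdot\omega)\omega$. As usual $f_*:=f_t(x,v_*)$. A point $z=(y,v)\in E$ also labels the \emph{line} $t\mapsto(y+tv,v)$, and $f^\#_t(y,v):=f_t(y+tv,v)$.

\noindent$(iii)$ We set $\ell(\alpha):=\alpha\log\alpha-\alpha+1$ and, for $q,b\ge0$,
\[
\Theta(q,b):=\sup_{\theta\in\R}\big\{\theta q-b(e^\theta-1)\big\}.
\]
Thus $\Theta$ is lower semicontinuous, $\Theta(q,b)=b\,\ell(q/b)$ for $b>0$, and $q\le\Theta(q,b)+2b$.

\section{Problem formulation and main results}\label{sec:main}

Fix $d\ge2$ and any $T>0$. The following assumption is in force throughout.

\begin{assumption}\label{ass}
\begin{enumerate}[label=\textnormal{(\roman*)}]
\item The kernel $B:\R^d\times\mathbb S^{d-1}\to\R_+$ is continuous, depends only on $|u|$ and $|u\cdot\omega|$, and satisfies $B(u,\omega)\le C\langle u\rangle$.
\item $V$ is a bounded, even, compactly supported probability density on $\R^d$. Moreover $\eps_n\to0$ and $n\eps_n^{d-1}\to\infty$.
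\item $\pi$ is a probability density on $E$ with $C^{-1}e^{-C|v|^2}\le\pi(x,v)\le CM(v)$, for some centered Maxwellian density $M$.
\end{enumerate}
\end{assumption}

The hard sphere kernel $B=|u\cdot\omega|$ is included. We set $\Bb(u):=\int B(u,\omega)\dd\omega$ and
\[
\lambda_\pi:=\sup\Big\{\lambda:\int e^{\lambda|v|^2}\dd\pi<\infty\Big\}\in(0,\infty).
\]

\subsection{The kinetic formulation}

A \emph{flux} is a measurable function $q:\Xc\to\R_+$ which is symmetric in $(v,v_*)$. Its gain and loss terms are
\[
\Gs q(t,x,v):=\int q(t,x,v',v'_*,\omega)\dd v_*\dd\omega,\qquad \Ls q(t,x,v):=\int q(t,x,v,v_*,\omega)\dd v_*\dd\omega .
\]
We use the same notation for non--symmetric $q$.

\begin{definition}
Let $f\in C([0,T];L^1(E))$ be a path of probability densities with bounded energy, and let $q$ be a flux. The pair $(f,q)$ is \emph{admissible} if $(\Gs q)^\#$ and $(\Ls q)^\#$ are integrable in time along almost every line and, for each $t$,
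\begin{equation}\label{eq:balance}
f^\#_t=f_0+\int_0^t(\Gs q-\Ls q)^\#_s\dd s\quad\text{a.e. on }E.
\end{equation}
Its cost is
\[
\Ic(f,q):=H(f_0|\pi)+\lambda_\pi\Big(\sup_{t\le T}\Ec(f_t)-\Ec(f_0)\Big)+\frac12\int_{\Xc}\Theta(q,Bff_*).
\]
The rate function on $\Dc$ is $I(f):=\inf\{\Ic(f,q):(f,q)\text{ admissible}\}$, with $\inf\emptyset=\infty$.
\end{definition}

\begin{remark}
By the definition of $\Theta$, the last term of $\Ic$ is the Lagrangian associated with the Hamiltonian $\frac12\int Bff_*(e^{p'+p'_*-p-p_*}-1)$ of {\rm\cite{Rez98,Bouchet,BGSS}}. The middle term accounts for energy hidden initially in a few fast particles, as in {\rm\cite{Heydecker,BBBC}}. It vanishes when energy is conserved.

The flux need not be integrable on $\Xc$. The pairs of zero cost are the mild solutions of the Boltzmann equation, in the sense of {\rm\cite{DL}}, which start from $\pi$ and satisfy $\Ec(f_t)\le\Ec(\pi)$.
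\end{remark}

Let $\Rc$ be the set of paths of probability densities $f\in C([0,T];L^1(E))$ such that, for some $\lambda>0$,
\begin{equation}\label{eq:class}
\int_0^T\!\!\int_{\T^d}\Big(\int_{\R^d}f\,(1+f)^\lambda\,e^{\lambda|v|^2}\dd v\Big)^2\dd x\dd t<\infty .
\end{equation}

\subsection{The $n$--particle formulation}

The initial states $(x^i_0,v^i_0)_{i\le n}$ are independent with law $\pi$. Between collisions, $\dot x^i_t=v^i_t$. Each unordered pair $\{i,j\}$ collides with parameter in $\mathrm d\omega$ at rate $c_{ij}(t,\omega)\dd\omega$, where
\[
c_{ij}(t,\omega):=\frac1nV_n(x^i_t-x^j_t)\,B(v^i_t-v^j_t,\omega).
\]
The two velocities $(v,v_*)$ are then replaced by $(v',v_*')$. The energy per particle $\Ec^n:=\frac1n\sum_i|v^i_t|^2$ is conserved, so there is no explosion. We denote by $\P^n$ the law of the process together with its list of collisions, and we set
\[
\mu^n_t:=\frac1n\sum_{i=1}^n\delta_{(x^i_t,v^i_t)} .
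\]

\begin{theorem}\label{thm:upper}
For every closed set $F\subset\Dc$,
\[
\limsup_{n\to\infty}\frac1n\log\P^n(\mu^n\in F)\le-\inf_FI .
\]
\end{theorem}

The converse inequality holds on $\Rc$.

\begin{theorem}\label{thm:lower}
For every open set $O\subset\Dc$,
\[
\liminf_{n\to\infty}\frac1n\log\P^n(\mu^n\in O)\ge-\inf_{O\cap\Rc}I .
\]
\end{theorem}

\begin{corollary}\label{cor:local}
For every $f\in\Rc$,
\[
\lim_{\delta\to0}\ \limsup_{n\to\infty}\frac1n\log\P^n\Big(\sup_{t\le T}\ds(\mu^n_t,f_t)<\delta\Big)=-I(f),
\]
and the same holds with $\liminf$ in place of $\limsup$.
\end{corollary}

\begin{remark}
Condition \eqref{eq:class} bears on the path alone and involves no derivative. It does not ask that the equation driven by the optimal flux have a unique solution. This is relevant because uniqueness is not to be expected for rough solutions; see the recent preprint {\rm\cite{OAInonuniq}}.
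\end{remark}

\begin{corollary}\label{cor:conc}
Let $(\fb,B\fb\fb_*)$ be admissible, with $\fb_0=\pi$ and $\int_0^T\|\int\fb_t\langle v\rangle^3\dd v\|_{L^\infty(\T^d)}\dd t<\infty$. Then, for every $\delta>0$,
\[
\limsup_{n\to\infty}\frac1n\log\P^n\Big(\sup_{t\le T}\ds(\mu^n_t,\fb_t)\ge\delta\Big)<0 .
\]
\end{corollary}

\section{Proofs of the main results}\label{sec:proofs}

\subsection{Technical results}

Let $\gamma:=M(v)\dd x\dd v$, and let $\Q^n$ be the law of the system started from $\gamma^{\otimes n}$. Then $\P^n\le C^n\Q^n$. The map $(v,v_*)\mapsto(v',v'_*)$ is an involution which preserves Lebesgue measure, $B$ and $MM_*$. Hence $\Q^n$ is stationary and invariant under the time reversal $(x_t,v_t)\mapsto(x_{T-t},-v_{T-t})$. The same is true for a group of particles that collide only among themselves.

We write $z^i_t:=(x^i_t-tv^i_t,v^i_t)$ for the line of particle $i$. It changes only at collisions. Under $\Q^n$ the lines at a fixed time are independent with law $\gamma$. Let $\tau^i_s$ be the first collision time of $i$ in $(s,T]$, with $\tau^i_s=\infty$ if there is none.

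A segment of bounded length on the torus visits the support of $V_n$ a bounded number of times. Therefore
\begin{equation}\label{eq:encounter}
\sup_{x}\int_0^TV_n(x+tu)\dd t\le C_\kappa\,\eps_n^{1-d}\qquad\text{for }\kappa\le|u|\le1/\kappa .
\end{equation}

A family of random variables $\xi^n(h)\ge0$ is called \emph{negligible} as $h\to h_0$ if
\[
\lim_{h\to h_0}\limsup_{n\to\infty}\frac1n\log\Q^n\big(\xi^n(h)>\eta\big)=-\infty\qquad\text{for all }\eta>0 .
\]
Since $\Q^n(\Ec^n>K)\le e^{n(C-K/C)}$, it suffices to check this on $\{\Ec^n\le K\}$ for each $K$. Finite sums of negligible families are negligible. We omit the index $n$ from $\xi^n$.

\subsubsection{Short flights}

Fix $0\le s<s'\le T$ and disjoint sets of labels $C_1,\dots,C_k$, all of size one or all of size two. The \emph{release time} $\sigma_a$ is the first time after $s$ at which a member of $C_a$ collides with a non--member. A particle is \emph{active} at time $t$ unless it belongs to some $C_a$ with $\sigma_a\ge t$. For $i\in C_a$ and $l$ active, let $\chi(t,i,l)\in\{0,1\}$ be a measurable function of the histories on $[s,t)$ of $C_a$ and of the active particles.

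\begin{lemma}\label{lem:isolation}
Let $\E^{\rm iso}$ denote expectation over the history of $C_a$, when this group starts at time $s$ from $\gamma^{\otimes|C_a|}$ and evolves alone with the rates $c_{ij}$. Suppose that, for all $a$, all $t$ and all histories of the active particles,
\begin{equation}\label{eq:rho}
\E^{\rm iso}\Big[\frac1n\sum_{i\in C_a}\ \sum_{l\ {\rm active}}\chi(t,i,l)\,V_n(x^i_t-x^l_t)\,\Bb(v^i_t-v^l_t)\Big]\le\rho .
\end{equation}
Consider the event that every $C_a$ is released by time $s'$, through a collision $(i,l)$ with $l$ active and $\chi(\sigma_a,i,l)=1$. Its $\Q^n$--probability is at most $(\rho(s'-s))^k$.
\end{lemma}

\begin{proof}
The law of a history on $[s,s']$ is
\[
\gamma^{\otimes n}(\mathrm dz)\prod_{\text{collisions}}c_{ij}(t,\omega)\dd t\dd\omega\ \exp\Big(-\int_s^{s'}\sum_{i<j}\int c_{ij}(t,\omega)\dd\omega\dd t\Big).
\]
On the event the release times are distinct. Fix their order and their values, say $\sigma_a=t_a$ with $t_1<\dots<t_k$. For each $a$ and $t<t_a$, delete from the exponent the pairs with exactly one member in $C_a$. This increases the density. What remains is the product of the $k$ rates of the releasing collisions and of a probability law. Under that law $C_a$ evolves alone until $t_a$ and then joins the active particles, which interact only among themselves.

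We integrate backwards in time. The evolution after $t_k$ contributes at most $1$. The history of $C_k$ enters only the last releasing rate and its mark $\chi$. Integrating over this history and over the last releasing collision gives at most $\rho$, by \eqref{eq:rho}. The evolution of the active particles on $(t_{k-1},t_k)$ then contributes at most $1$, and we continue with $C_{k-1}$. The result is at most $\rho^k$. The ordered times contribute $(s'-s)^k/k!$, and there are $k!$ orders.
\end{proof}

The \emph{partner} of $i$ below is the particle with which it collides at time $\tau^i_s\le T$. Define
\begin{align*}
\xi_1(h)&:=\sup_s\tfrac1n\#\{i:\tau^i_s\le s+h\},\\
\xi_2(s,h)&:=\tfrac1n\#\{i:\text{the partner of $i$ has a collision in }(s\vee(\tau^i_s-h),\tau^i_s)\},\\
\xi_3(s,h)&:=\tfrac1n\#\{i:\text{the partner $j$ of $i$ has $\tau^j_s=\tau^i_s$, and $i$ or $j$ has a collision in }(\tau^i_s,\tau^i_s+h]\}.
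\end{align*}

\begin{lemma}\label{lem:short}
For fixed $s$, the variables $\xi_1,\xi_2,\xi_3$ are negligible as $h\to0$. So are their analogues for the reversed process.
\end{lemma}

\begin{proof}
The last sentence follows from reversibility. We work on $\{\Ec^n\le K\}$, and constants may depend on $K$. Every mark $\chi$ includes the condition that the active particles have total energy at most $Kn$. Note that $\int\Bb(v-v^l)M(v)\dd v\le C\langle v^l\rangle$.

\step{1}{counting} Suppose that at least $\eta n$ disjoint groups are released by time $s'$ in a prescribed way. If the outside partner of one of them lies in another, then the latter is released no later than the former. Discard one group from each couple released at the same time. We can then keep $k=\lceil\eta n/2\rceil$ groups whose partners are all active.

There are at most $n^k/k!$ families of singletons and $n^{2k}/k!$ families of pairs. Suppose that \eqref{eq:rho} holds with $\rho=\rho_0$ for singletons, or with $\rho=\rho_0/n$ for pairs. By Lemma \ref{lem:isolation}, the probability is at most
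\[
\frac{(n\rho_0(s'-s))^k}{k!}\le\Big(\frac{2e\rho_0(s'-s)}{\eta}\Big)^k .
\]
It is therefore enough to make $\rho_0(s'-s)$ small.

\step{2}{the variables $\xi_1$ and $\xi_2$} For $\xi_1$, use singletons with $\rho_0=C$ on the finitely many intervals $[s,(s+2h)\wedge T]$, $s\in h\N$.

For $\xi_2$ we may work on $\{\xi_1(h)\le\eta'\}$, with $\eta'$ arbitrarily small. Let $\chi$ require that at most $\eta'n$ active particles have a collision in $(s\vee(t-h),t)$, and that $l$ is one of them. The Cauchy--Schwarz inequality gives $\rho_0=C\sqrt{\eta'}$.

\step{3}{the variable $\xi_3$} First discard the particles whose collision at time $\tau^i_s$ has relative speed outside $[\kappa,1/\kappa]$. We have $\Bb(u)\1_{\{|u|>1/\kappa\}}\le C\kappa|u|^2$, so Step 1 applies with $\rho_0=C\kappa$. Their proportion is negligible as $\kappa\to0$.

Fix $\kappa$. Let $N$ count the remaining pairs whose next collision is again a mutual one. There are at most $n/2$ pairs, and their relative speed is unchanged. By \eqref{eq:encounter}, the compensator of $N$ is at most $C_\kappa\eps_n^{1-d}=o(n)$. Hence $\Q^n(N>\eta n)\le\exp(-\theta\eta n+(e^\theta-1)o(n))$ for every $\theta>0$.

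Each of the other pairs is released at most a time $h$ after its mutual collision. Let $\chi$ require that the pair $\{i,j\}$ has a collision in $[s\vee(t-h),t)$. By reversibility of the isolated pair, the conditional probability of this, given the state of the pair at time $t$, is at most
\[
\frac1n\int_0^hV_n\big(x^i_t-x^j_t-r(v^i_t-v^j_t)\big)\,\Bb(v^i_t-v^j_t)\dd r .
\]
Insert this in \eqref{eq:rho} and integrate over $x^j_t$, then over $x^i_t$, then over the two velocities. This gives $\rho=Ch/n$, and Step 1 concludes.
\end{proof}

Let $\H:=\{T2^{-k}:k\in\N\}$. The multiples of elements of $\H$ are called \emph{dyadic} times; almost surely no collision occurs at such a time. For $h\in\H$, let $\lfloor t\rfloor_h$ be the largest multiple of $h$ smaller than $t$.

A collision at time $t$ is \emph{$h$--regular} if neither of its two particles has a collision in $(\lfloor t\rfloor_h,t)$. A \emph{flight} is a maximal time interval during which a given particle does not collide. For $m\in\H$, a flight is \emph{$m$--good} if it starts at time $0$ or at an $m$--regular collision. All flights are declared $0$--good. Both properties become weaker when $h$ or $m$ decreases.

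\begin{lemma}\label{lem:good}
\begin{enumerate}[label=\textnormal{(\roman*)}]
\item For dyadic $s$, the proportion of particles whose flight at time $s$ is not $m$--good is negligible as $m\to0$.
\item For $m\in\H$, the number of $m$--good flights ending in a collision which is not $h$--regular, divided by $n$, is negligible as $h\to0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Take $h_1\in\H$ with $s\in h_1\N$. Let the flight of $i$ at time $s$ start at time $t$, at a collision with $j$ which is not $m$--regular. If $j$ has a collision in $(t,s\wedge(t+h_1))$, then $i$ is counted by the reversed variable $\xi_2$ issued from $s$, with parameter $h_1$. Otherwise $i$ and $j$ are both free until the first point $s_1\in h_1\N$ after $t$. Then $i$ is counted by the reversed variable $\xi_3$ issued from $s_1$, with parameter $m$. There are finitely many $s_1$. Let $m\to0$ and then $h_1\to0$.

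(ii) Take $h_1\in\H$ with $h\le h_1$, and let the flight end at time $t$. If it starts after $\lfloor t\rfloor_{h_1}$, it is counted by some $\xi_3(s,h_1)$ with $s\in m\N$. Otherwise it is counted by $\xi_2(\lfloor t\rfloor_{h_1},h)$. Let $h\to0$ and then $h_1\to0$.
\end{proof}

\subsubsection{Regularity of the local field, uniformly over subsets}

Fix $\Psi\in C_c([0,T]\times\T^d\times\R^d\times\R^d)$ and an interval $\mathsf I\subset[0,T]$. For lines $z=(y,v)$ and $z_*=(y_*,v_*)$, set
\[
W_n(z,z_*):=\int_{\mathsf I}V_n\big(y-y_*+t(v-v_*)\big)\,\Psi(t,y+tv,v,v_*)\dd t .
\]
Let $K_\delta$ be a continuous even probability density supported in $\{|x|\le\delta\}$. Define $W^\delta\in C_c(E\times E)$ by the same formula with $K_\delta$ in place of $V_n$. Writing $z^i_s=(y^i_s,v^i_s)$, we also set
\[
D^i_s:=\frac1n\sum_{j\ne i}\int_0^TV_n\big(y^i_s-y^j_s+t(v^i_s-v^j_s)\big)\dd t .
\]
This variable depends only on the configuration at time $s$.

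\begin{proposition}\label{prop:field}
For fixed $s$, the variable
\[
\max_{S\subset\{1,\dots,n\}}\ \frac1n\sum_{i=1}^n1\wedge\Big|\frac1n\sum_{j\in S\setminus\{i\}}(W_n-W^\delta)(z^i_s,z^j_s)\Big|
\]
is negligible as $\delta\to0$. The variable $\frac1n\#\{i:D^i_s>L\}$ is negligible as $L\to\infty$.
\end{proposition}

\begin{proof}
Write $z^i=z^i_s$. For a kernel $U$ on $E\times E$, put $F_S(z):=\frac1n\sum_{j\in S}U(z,z^j)$.

\step{1}{decoupling} Let $A$ be a uniformly distributed subset of the labels. The function $1\wedge|\cdot|$ is subadditive, and $A$ has the same law as its complement. Hence
\[
1\wedge|F_{S\setminus\{i\}}(z^i)|\le4\,\E_A\big[\1_{\{i\notin A\}}\big(1\wedge|F_{S\cap A}(z^i)|\big)\big].
\]
So $\xi:=\max_S\frac1n\sum_i1\wedge|F_{S\setminus\{i\}}(z^i)|$ is at most $4\max_S\frac1n\sum_{i\notin S}1\wedge|F_S(z^i)|$.

Fix $S$ and $\theta\in(0,1)$, and condition on $(z^j)_{j\in S}$. The other lines are independent with law $\gamma$. If $\|F_S\|_{L^1(\gamma)}\le\theta$, Chernoff's bound with exponent $\log(1/\theta)$ applies to the sum over $i\notin S$. A union bound over $S$ gives
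\begin{equation}\label{eq:dec}
\Q^n(\xi>\eta)\le2^n\Big(e^n\theta^{\eta n/4}+\max_S\Q^n\big(\|F_S\|_{L^1(\gamma)}>\theta\big)\Big).
\end{equation}
For the kernel defining $D^i_s/L$, we always have $\|F_S\|_{L^1(\gamma)}\le T/L$. This proves the second assertion.

\step{2}{one subset} Now let $U:=W_n-W^\delta$ and $U^*\phi(z_*):=\int\phi(z)U(z,z_*)\dd z$. For $|\phi|\le1$ we have $|U^*\phi|\le C$. Lemma \ref{lem:averaging} gives $\|U^*\phi\|_{L^2(\gamma)}\le\sigma$, where $\sigma=\sigma(n,\delta)$ satisfies $\lim_\delta\limsup_n\sigma=0$. Consequently $n\|F_S\|_{L^1(\mathrm dz)}\le Z+n\sigma$, with
\[
Z:=\int\Big|\sum_{j\in S}\big(U(z,z^j)-\E U(z,z^j)\big)\Big|\dd z=\sup_{|\phi|\le1}\sum_{j\in S}\big(U^*\phi(z^j)-\E U^*\phi(z^j)\big).
\]
The supremum may be taken over a countable set of $\phi$.

Split $U$ according to whether $|v-v_*|<\kappa$. The first part contributes at most $C\kappa^dn$ to $\E Z$. For small $\kappa$, the second part is bounded by $C_\kappa\eps_n^{1-d}+C_\delta$, by \eqref{eq:encounter}. It also has a bounded integral and a compact support independent of $n$. Computing the variance, it contributes at most $C\sqrt{n(C_\kappa\eps_n^{1-d}+C_\delta)}$. Since $n\eps_n^{d-1}\to\infty$, we obtain $\E Z=o(n)$ for fixed $\delta$, uniformly in $S$.

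We use Talagrand's inequality \cite{Talagrand} in Bousquet's form \cite{Bousquet}. Let $Z$ be the supremum, over a countable class of centered functions bounded by $b$ and with variance at most $\sigma^2$, of their sums over $k\le n$ i.i.d.\ variables. Then, for $x>0$,
\[
\Pr(Z\ge\E Z+x)\le\exp\Big(-\frac x{2b}\log\Big(1+\frac{bx}{n\sigma^2+2b\,\E Z}\Big)\Big).
\]
Take $x$ to be a small multiple of $\theta n$. For every $\theta>0$, this gives
\[
\lim_{\delta\to0}\limsup_{n\to\infty}\frac1n\log\max_S\Q^n\big(\|F_S\|_{L^1(\gamma)}>\theta\big)=-\infty .
\]
We conclude by letting $\theta\to0$ in \eqref{eq:dec}.
\end{proof}

\subsection{From the particle system to admissible pairs (proof of Theorem \ref{thm:upper})}

Let $a<\infty$. We say that laws $\Pt^n\ll\P^n$, given for infinitely many $n$, have \emph{cost at most $a$} if
\[
\Pt^n\Big(\frac1n\log\frac{\mathrm d\Pt^n}{\mathrm d\P^n}>a+\eta\Big)\to0\qquad\text{for all }\eta>0 .
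\]
Markov's inequality then gives, for nonnegative random variables $Z_n$ and all $\eta>0$,
\begin{equation}\label{eq:transfer}
\E^{\P^n}[Z_n]\le1\quad\Longrightarrow\quad\Pt^n\big(\tfrac1n\log Z_n>a+\eta\big)\to0 .
\end{equation}
In particular $\Ec^n$ is tight under $\Pt^n$. Also, a negligible family satisfies $\Pt^n(\xi(h)>\eta)\to0$ once $h$ is close enough to $h_0$, in terms of $a$ and $\eta$ only. We fix such laws throughout this subsection.

\subsubsection{The limiting objects}\label{sec:objects}

For a set $S$ of labels attached to a time $s$, let $S(t):=\{i\in S:\tau^i_s>t\}$ be its \emph{survivors} at time $t$. For $m\in\H\cup\{0\}$ and $L\in\N\cup\{\infty\}$, let $S^{m,L}_s$ be the set of $i$ whose flight at time $s$ is $m$--good and for which $D^i_s\le L$.

For $h\in\H$, define a measure on $\Xc$ by
\[
J^{n,m,h,L}:=\frac1n\sum\delta_{(t,\,x^i_t,\,v^i_{t-},\,v^j_{t-},\,\omega)} .
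\]
The sum runs over the $h$--regular collisions and over both orderings $(i,j)$ of their particles, subject to $i\in S^{m,L}_{\lfloor t\rfloor_h}$. Each particle has at most one $h$--regular collision per grid interval. So this measure has mass at most $T/h$, and it gives mass at most $2T\Ec^n/(hR^2)$ to $\{|v|\vee|v_*|>R\}$.

Consider the countable collection formed by $\Ec^n$, the measures $J^{n,m,h,L}$, and the measures $\frac1n\sum_{i\in S^{m,L}_s(t)}\delta_{z^i_s}$ for dyadic $s\le t$. It is tight. We extract a subsequence and use Skorokhod's representation, on a space enlarged to carry the particle systems, so that all these objects converge almost surely. After a further extraction, the countably many bounds in probability that we use also hold almost surely for large $n$. For this purpose, test functions are taken from countable dense families fixed in advance. We now fix an outcome, and we write $\Ec_\infty$ and $J^{m,h,L}$ for the limits.

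Apply \eqref{eq:transfer} to $Z_n=C^{-n}\exp\big(\sum_i\phi(z^i_s)-n\log\int e^\phi\dd\gamma\big)$ with $\phi\in C_c(E)$. It shows that the limit of $\frac1n\sum_i\delta_{z^i_s}$ has finite entropy relative to $\gamma$. Hence all the limiting measures on $E$ have densities.

By Lemma \ref{lem:short} there is a deterministic function $\varpi$, depending only on $a$, with $\varpi(0+)=0$ and $\limsup_n\xi_1(h)\le\varpi(h)$. Therefore the limits extend from dyadic times to $L^1$--continuous curves, and the weak convergence is uniform in $t$.

In the physical variables $(x,v)$, let $u^m_t$ be the limiting density of the particles on $m$--good flights, and let $p^{m,h,L}_t$ be that of $S^{m,L}_{\lfloor t\rfloor_h}(t)$. Put $f:=u^0$ and $r^h:=p^{0,h,\infty}$. Then $\mu^n\to f$ uniformly on $[0,T]$, and $\Ec(f_t)\le\Ec_\infty$. Proposition \ref{prop:field} and Lemmas \ref{lem:short} and \ref{lem:good}(i) give the following monotone limits in norm:
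\begin{equation}\label{eq:mono}
\begin{gathered}
p^{m,h,L}_t\uparrow p^{m,h,\infty}_t,\quad J^{m,h,L}\uparrow J^{m,h,\infty}\quad(L\to\infty),\qquad p^{m,h,\infty}_t\uparrow u^m_t\quad(h\to0),\\
u^m_t\uparrow f_t,\quad J^{m,h,\infty}\uparrow J^{0,h,\infty}\quad(m\to0),\qquad\|f_t-r^h_t\|\le\varpi(h).
\end{gathered}
\end{equation}

The next lemma identifies the local field. For $g\in L^1(E)$, set
\[
\Lambda[g](z):=\int_{\mathsf I}\int\Psi(t,y+tv,v,v_*)\,g\big(y+t(v-v_*),v_*\big)\dd v_*\dd t .
\]
Then $\|\Lambda[g]\|\le C|\mathsf I|\,\|g\|$.

\begin{lemma}\label{lem:ident}
Let $s<s'$ be dyadic. Let $S,\widetilde S$ be any sets of labels, depending on $n$ and on the outcome. Suppose that the measures $\frac1n\sum\delta_{z^i_s}$ over $S(t)$ and over $\widetilde S(t)$ converge to $p^\#_t$ and $\tilde p^\#_t$, for all dyadic $t\in[s,s']$.
\begin{enumerate}[label=\textnormal{(\roman*)}]
\item Let $t_1,t_2\in[s,s']$ and the endpoints of $\mathsf I$ be dyadic, and put $\Lambda^i:=\frac1n\sum_{j\in\widetilde S(t_2)\setminus\{i\}}W_n(z^i_s,z^j_s)$. Then
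\[
\frac1n\sum_{i\in S(t_1)}\delta_{(z^i_s,\Lambda^i)}\longrightarrow p^\#_{t_1}(z)\dd z\ \delta_{\Lambda[\tilde p^\#_{t_2}](z)} .
\]
\item Suppose that $\frac1n\sum_{j\ne i}W_n(z^i_s,z^j_s)$, computed with $|\Psi|$ and $\mathsf I=[s,s']$, is bounded uniformly in $n$ and $i\in S$. Then
\[
\frac1{n^2}\int_s^{s'}\sum_{i\in S(t)}\ \sum_{j\in\widetilde S(t)\setminus\{i\}}V_n(x^i_t-x^j_t)\,\Psi(t,x^i_t,v^i_t,v^j_t)\dd t\longrightarrow\int_s^{s'}\!\!\int\Psi\,p\,\tilde p_*\dd x\dd v\dd v_*\dd t ,
\]
and the limit is finite.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Test against a bounded Lipschitz function. Proposition \ref{prop:field} allows us to replace $W_n$ by $W^\delta$, with an error that vanishes as $n\to\infty$ and then $\delta\to0$. Since $W^\delta\in C_c$, the function $\frac1n\sum_{j\in\widetilde S(t_2)}W^\delta(\cdot,z^j_s)$ converges uniformly to the continuous function $\Lambda[K_\delta*_y\tilde p^\#_{t_2}]$. As $\delta\to0$, this tends to $\Lambda[\tilde p^\#_{t_2}]$ in $L^1(E)$, hence in measure with respect to $p^\#_{t_1}$.

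(ii) We may assume $\Psi\ge0$. Take a dyadic partition of $[s,s']$. The sets $S(t)$ and $\widetilde S(t)$ decrease with $t$. Freezing them at the left endpoint of each interval gives an upper bound, and freezing them at the right endpoint gives a lower bound. Each bound is a finite sum of averages of fields $\Lambda^i$ as in (i), and these fields are uniformly bounded. So each bound converges to the finite integral of $\Psi p\tilde p_*$ with $p^\#$ and $\tilde p^\#$ frozen in the same way. These two densities are decreasing and $L^1$--continuous in $t$. As the partition is refined, both integrals converge to the stated limit by dominated convergence.
\end{proof}

\subsubsection{Entropy inequality and balance equation}

\begin{proposition}\label{prop:limit}
Almost surely, the measures $J^{0,h,\infty}$ have densities which increase to a flux $q$ as $h\to0$. The pair $(f,q)$ is admissible, and $\Ic(f,q)\le a$.
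\end{proposition}

\begin{proof}
\step{1}{exponential martingales} Fix $m,h$ and $L<\infty$, and write $J^n=J^{n,m,h,L}$. Let $A^n$ be its compensator under $\P^n$. Applying Lemma \ref{lem:ident}(ii) on each grid interval gives
\begin{equation}\label{eq:comp}
A^n(\Phi)\longrightarrow A^{m,h,L}(\Phi),\qquad A^{m,h,L}:=B\,p^{m,h,L}\,r^h_*,\qquad\Phi\in C_c(\Xc).
\end{equation}
A collision contributes two terms to $nJ^n(\Phi)$, one for each ordering; call them $\theta_1$ and $\theta_2$. Since $e^{(\theta_1+\theta_2)/2}-1\le\frac12(e^{\theta_1}-1)+\frac12(e^{\theta_2}-1)$, the variable
\[
\exp\Big(n\Big[\int(\phi+\lambda|v|^2)\dd\mu^n_0-\log\int e^{\phi+\lambda|v|^2}\dd\pi+\tfrac12J^n(\Phi)-\tfrac12A^n(e^\Phi-1)\Big]\Big)
\]
has $\P^n$--expectation at most $1$, for $\phi\in C_c(E)$ and $0\le\lambda<\lambda_\pi$. Use \eqref{eq:transfer} and \eqref{eq:comp}, optimize over $\phi$, and let $\lambda\uparrow\lambda_\pi$. This yields
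\[
I_0+\tfrac12\big[J^{m,h,L}(\Phi)-A^{m,h,L}(e^\Phi-1)\big]\le a,\qquad I_0:=H(f_0|\pi)+\lambda_\pi(\Ec_\infty-\Ec(f_0))\ge0 .
\]
Letting $\Phi\downarrow-1$ bounds the mass of $A^{m,h,L}$ uniformly in $L$. So $A^{m,h,\infty}$ is a finite measure, and the inequality extends to $L=\infty$. Taking the supremum over $\Phi$ shows that $J^{m,h,\infty}$ has a density $q^{m,h}$, with
\[
I_0+\tfrac12\int\Theta\big(q^{m,h},Bp^{m,h,\infty}r^h_*\big)\le a .
\]
The functions $q^{m,h}$ increase as $h\downarrow0$; call their limit $q^m$. By \eqref{eq:mono} and Fatou's lemma,
\begin{equation}\label{eq:entropy}
I_0+\tfrac12\int\Theta(q^m,Bu^mf_*)\le a,\qquad m\in\H\cup\{0\}.
\end{equation}
Set $q:=q^0$. It is finite almost everywhere by \eqref{eq:entropy}. It is symmetric because colliding particles are at distance $O(\eps_n)$. Moreover $q^m\uparrow q$ as $m\to0$, by \eqref{eq:mono}. The case $m=0$ of \eqref{eq:entropy} gives the bound on the cost. It remains to prove admissibility.

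\step{2}{balance for good flights} Let $m\in\H$. Apart from the initial ones, the $m$--good flights are created by the collisions recorded in $J^{n,0,m,\infty}$. They are destroyed by a set of ordered collisions whose normalized counting measure has mass at most $1+T/m$. By Lemma \ref{lem:good}(ii), this measure is close in norm to $J^{n,m,h,\infty}$ for small $h$. It therefore converges weakly to $q^m$. Test the exact particle balance against a bounded continuous function of the line and pass to the limit. We obtain
\begin{equation}\label{eq:um}
(u^m_t)^\#=f_0+\int_0^t\big(\Gs q^{0,m}-\Ls q^m\big)^\#_s\dd s ,
\end{equation}
where both terms are in $L^1([0,T]\times E)$.

\step{3}{integrability along lines} Put $\nu:=\int\Bb(v-v_*)f_*\dd v_*$ and $\Gamma:=\int_0^T\nu^\#_t\dd t$. The energy bound shows that $\Gamma$ is locally integrable on $E$, hence finite almost everywhere. From $q\le\Theta(q,b)+2b$ and \eqref{eq:entropy},
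\[
\Ls q^m\le\theta^m+2u^m\nu,\qquad\text{where }\theta^m\ge0\text{ and }\|\theta^m\|_{L^1([0,T]\times E)}\le2a .
\]
Let $N^m:=\int_0^T(\theta^m_t)^\#\dd t$. Along almost every line, \eqref{eq:um} gives $\partial_t(u^m)^\#\ge-(\theta^m+2u^m\nu)^\#$. Integrating backwards from $T$ gives $\sup_t(u^m_t)^\#\le e^{2\Gamma}(f^\#_T+N^m)$. Hence
\[
\int_0^T(\Ls q^m)^\#_t\dd t\le N^m+2\Gamma e^{2\Gamma}\big(f^\#_T+N^m\big).
\]
By Fatou's lemma, $\liminf_{m\to0}N^m<\infty$ almost everywhere. By monotone convergence, $(\Ls q)^\#$ is then integrable along almost every line. Equation \eqref{eq:um} at $t=T$ gives the same for $(\Gs q)^\#$. Letting $m\to0$ in \eqref{eq:um} yields \eqref{eq:balance}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:upper}]
Let $a:=-\limsup_n\frac1n\log\P^n(\mu^n\in F)$, and assume $a<\infty$. Along a subsequence, the laws $\P^n(\,\cdot\,|\,\mu^n\in F)$ have cost at most $a$. Since $F$ is closed, the limit $f$ belongs to $F$ almost surely. By Proposition \ref{prop:limit},
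\begin{equation}\label{eq:attained}
\text{there is an admissible pair $(f,q)$ with $f\in F$ and $\Ic(f,q)\le a$.}
\end{equation}
Hence $\inf_FI\le a$.
\end{proof}

\subsection{From admissible pairs to the particle system (proof of Theorem \ref{thm:lower})}

Call an admissible pair $(\fb,\bar q)$ \emph{bounded} if, for some $R\ge1$,
\[
\fb\le R\,\1_{\{|v|\le R\}},\qquad\bar q=\bar\alpha B\fb\fb_*\quad\text{with $\bar\alpha$ symmetric and }0\le\bar\alpha\le R .
\]
Such a pair conserves energy, and $|\partial_t\fb^\#|\le C$. Theorem \ref{thm:lower} follows from the next proposition and the approximation result of Lemma \ref{lem:approx}.

\begin{proposition}\label{prop:lower}
If $(\fb,\bar q)$ is bounded and $O$ is a neighborhood of $\fb$ in $\Dc$, then
\[
\liminf_{n\to\infty}\frac1n\log\P^n(\mu^n\in O)\ge-\Ic(\fb,\bar q).
\]
\end{proposition}

\begin{proof}
We cannot tilt all collisions, because their number is not controlled. We tilt only regular collisions between particles that see a bounded local field.

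We may take $\bar\alpha=1$ when $|v|\vee|v_*|>R$. Fix $\eta\in(0,1)$ and $h\in\H$. Below, constants depend on $R$ but not on $\eta$ or $h$. Choose a continuous symmetric function $\beta:\Xc\to(0,R]$, equal to $1$ when $|v|\vee|v_*|\ge R+1$, with $\int_{\Xc}|\beta-\bar\alpha|\le\eta$. Choose $\psi\in C_c(\R^d;[0,1])$ equal to $1$ on $\{|v|\le R+1\}$, and set $c_R:=2R\int\psi$.

\step{1}{the controlled system} For $s\in h\N$, define $W_n$ and $\Lambda$ with $\mathsf I=[s,s+h]$ and $\Psi=\psi(v)\psi(v_*)$. Let
\[
G_s:=\Big\{i:\frac1n\sum_{j\ne i}W_n(z^i_s,z^j_s)\le c_Rh\Big\}.
\]
A pair is \emph{tilted} at time $t\in(s,s+h]$ if both its particles are in $G_s$ and have no collision in $(s,t)$. Under $\Pt^n$, the initial states are independent with law $\fb_0$, and the rate of a tilted pair is multiplied by
\[
\beta_{ij}:=\tfrac12\big(\beta(t,x^i_t,v^i_t,v^j_t,\omega)+\beta(t,x^j_t,v^j_t,v^i_t,\omega)\big).
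\]
All other rates are unchanged. For particles within range, $\beta_{ij}=\beta(t,x^i_t,v^i_t,v^j_t,\omega)+o(1)$ uniformly.

There are at most $nT/h$ tilted collisions, and $\log\beta$ is bounded. Girsanov's formula, the law of large numbers at time $0$ and a second moment bound on the martingale give, in $\Pt^n$--probability,
\begin{equation}\label{eq:girsanov}
\frac1n\log\frac{\mathrm d\Pt^n}{\mathrm d\P^n}=H(\fb_0|\pi)+\frac1n\int_0^T\sum_{\{i,j\}\text{ tilted}}\int\ell(\beta_{ij})\,c_{ij}\dd\omega\dd t+o(1).
\end{equation}
By the definition of $G_s$, the middle term is at most $Cc_RT$. So the laws $\Pt^n$ have cost at most some $a$ which \emph{does not depend on $\eta$ or $h$}. The same is then true of $\varpi$.

Start from any subsequence and apply Section \ref{sec:objects}, adding the survivors of the sets $G_s$ to the collection. Let $\rh_t$ be the limiting density of $G_s(t)$, for $t\in(s,s+h]$. With $\widehat D_s:=\Lambda[f_s^\#]$, Lemma \ref{lem:ident}(i) gives
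\begin{equation}\label{eq:rhat}
(r^h_t)^\#\,\1_{\{\widehat D_s<c_Rh\}}\le\rh^\#_t\le(r^h_t)^\#\,\1_{\{\widehat D_s\le c_Rh\}} .
\end{equation}
We also have $f_0=\fb_0$ and $\Ec(f_t)\le\Ec_\infty=\Ec(\fb_t)$. By Lemma \ref{lem:ident}(ii), the right side of \eqref{eq:girsanov} converges to
\begin{equation}\label{eq:limitcost}
H(\fb_0|\pi)+\frac12\int_{\Xc}\ell(\beta)\,B\,\rh\,\rh_* .
\end{equation}

\step{2}{the limiting flux} Let $h'\le h$, $L<\infty$ and $\Phi\in C_c(\Xc)$. The variable $J^{n,0,h',L}(\Phi)$ is built from at most $nT/h'$ jumps of size $O(1/n)$. It therefore differs from its $\Pt^n$--compensator by $o(1)$ in $L^2$.

A collision of a tilted pair is $h'$--regular. So this compensator equals the one in \eqref{eq:comp}, plus the integral of $(\beta_{ij}-1)\Phi\,c_{ij}/n$ over the ordered tilted pairs with $D^i_{\lfloor t\rfloor_{h'}}\le L$. By the definition of $G_s$, dropping this last restriction changes the result by at most
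\[
C\|\Phi\|_\infty\,c_Rh\sum_{s'\in h'\N}\frac1n\#\{i:D^i_{s'}>L\}.
\]
Let $n\to\infty$, using Lemma \ref{lem:ident}(ii), and then let $L\to\infty$. We get $q^{0,h'}=Br^{h'}r^{h'}_*+(\beta-1)B\rh\rh_*$. Letting $h'\to0$, the flux of Proposition \ref{prop:limit} is
\begin{equation}\label{eq:flux}
q=B(ff_*-\rh\rh_*)+\beta B\rh\rh_* .
\end{equation}

\step{3}{stability} Put $w:=(\fb-f)_+$ and $\Delta:=|f-\fb|+(\fb-\rh)_+$. Both $f$ and $\fb$ satisfy \eqref{eq:balance}, so along almost every line
\[
\partial_tw^\#\le\big(\Gs(\bar q-q)_++\1_{\{w>0\}}\Ls(q-\bar q)_+\big)^\# .
\]
We have $\rh\le f\le\fb+\Delta$, $\ \fb-\rh\le\Delta$ and $f-\rh\le\Delta$. Hence $\fb\fb_*-\rh\rh_*\le\fb\Delta_*+\Delta\fb_*$. On $\{w>0\}$ we have $\rh\le f\le\fb$, so there
\[
ff_*-\rh\rh_*\le2\fb\Delta_*+\Delta\fb_*,\qquad\rh\rh_*\le\fb\fb_*+\fb\Delta_* .
\]
By \eqref{eq:flux}, both $(\bar q-q)_+$ and $\1_{\{w>0\}}(q-\bar q)_+$ are bounded by $B\big(|\beta-\bar\alpha|\fb\fb_*+C\fb\Delta_*+C\Delta\fb_*\big)$. Integrating,
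\begin{equation}\label{eq:gronwall}
\|w_t\|\le C\eta+C\int_0^t\|\langle v\rangle\Delta_{t'}\|\dd t' .
\end{equation}

The function $w$ is supported in $\{|v|\le R\}$. The density $f_t$ has the same mass as $\fb_t$ and no more energy. Therefore
\[
\|\langle v\rangle^2(f_t-\fb_t)\|\le2\|\langle v\rangle^2w_t\|\le C\|w_t\| .
\]
Next, $\Lambda[\fb^\#_s]\le c_Rh/2$. By Markov's inequality, the set $\{\widehat D_s\ge c_Rh\}$ has Lebesgue measure at most $Ch^{-1}\|\Lambda[|f^\#_s-\fb^\#_s|]\|\le C\|w_s\|$. With \eqref{eq:rhat} and \eqref{eq:mono}, this gives
\[
\|(\fb_t-\rh_t)_+\|\le\|w_t\|+\varpi(h)+C\|w_s\|,\qquad s=\lfloor t\rfloor_h .
\]
Gronwall's lemma, applied to $\sup_{t'\le t}\|w_{t'}\|$ in \eqref{eq:gronwall}, yields
\begin{equation}\label{eq:close}
\sup_{t\le T}\|f_t-\fb_t\|\le C(\eta+\varpi(h)).
\end{equation}

\step{4}{the cost} We have $\ell(\beta)B\le C\psi\psi_*$ and
\[
\rh\rh_*\le\fb\fb_*+(\rh-\fb)_+\rh_*+\fb(\rh_*-\fb_*)_+ .
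\]
The last term is controlled by \eqref{eq:close}. For the middle term, let $t\in(s,s+h]$. Then $\rh^\#_t\le f^\#_s$ and, by \eqref{eq:rhat},
\[
(\rh^\#_t-\fb^\#_t)_+\le\big(|f^\#_s-\fb^\#_s|+Ch\big)\1_{\{\widehat D_s\le c_Rh\}} .
\]
Since $\widehat D_s$ vanishes for $v$ outside the support of $\psi$, it follows that
\[
\int_s^{s+h}\!\!\int\psi\psi_*(\rh-\fb)_+\rh_*\le\int\big(|f^\#_s-\fb^\#_s|+Ch\big)\widehat D_s\1_{\{\widehat D_s\le c_Rh\}}\dd z\le Ch\big(\|f_s-\fb_s\|+h\big).
\]
Summing over $s$, the quantity \eqref{eq:limitcost} is at most
\[
H(\fb_0|\pi)+\frac12\int\ell(\beta)B\fb\fb_*+C(\eta+\varpi(h)+h).
\]
This bound is deterministic, and it tends to $\Ic(\fb,\bar q)$ as $\eta,h\to0$.

Given $\delta>0$, choose $\eta$ and $h$ small enough. The initial subsequence was arbitrary. Hence the event
\[
\Omega_n:=\Big\{\mu^n\in O,\ \frac1n\log\frac{\mathrm d\Pt^n}{\mathrm d\P^n}\le\Ic(\fb,\bar q)+\delta\Big\}
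\]
satisfies $\Pt^n(\Omega_n)\to1$. We conclude from $\P^n(\mu^n\in O)\ge e^{-n(\Ic(\fb,\bar q)+\delta)}\,\Pt^n(\Omega_n)$.
\end{proof}

\subsection{Consequences (proof of Corollaries \ref{cor:local} and \ref{cor:conc})}

In Corollary \ref{cor:local}, the lower bound is Theorem \ref{thm:lower}. For the upper bound, suppose that the limit with $\limsup$ equals $-a>-\infty$. Choose $\delta_n\to0$ slowly along a subsequence, so that the laws conditioned on $\{\sup_t\ds(\mu^n_t,f_t)<\delta_n\}$ have cost at most $a$. Under these laws $\mu^n\to f$. Proposition \ref{prop:limit} then gives $I(f)\le a$.

In Corollary \ref{cor:conc}, the set $F:=\{\mu:\sup_t\ds(\mu_t,\fb_t)\ge\delta\}$ is closed, because $\fb$ is continuous. If the conclusion failed, \eqref{eq:attained} would give a pair $(f,q)$ of zero cost with $f\in F$. This contradicts Lemma \ref{lem:weakstrong}. \qed

\appendix
\section{Some technical results}

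The first lemma is a form of the averaging lemma of \cite{GLPS}. We use the notation of the proof of Proposition \ref{prop:field}.

\begin{lemma}\label{lem:averaging}
For $U=W_n-W^\delta$, we have $\displaystyle\lim_{\delta\to0}\limsup_{n\to\infty}\sup_{|\phi|\le1}\|U^*\phi\|_{L^2(\gamma)}=0$.
\end{lemma}

\begin{proof}
Restrict all velocities to a fixed ball of radius $R$. Changing $\Psi$ by at most $\eta$ in supremum norm changes $U^*\phi$ by at most $C\eta$. By the Stone--Weierstrass theorem, we may thus assume $\Psi(t,y+tv,v,v_*)=b_1(t,v_*)\,b_2(y,v)$, with $b_1,b_2$ bounded and supported in that ball.

Put $g:=\phi b_2$ and $\varrho_t(x):=\int g(x-tv,v)\dd v$. Then
\[
U^*\phi(z_*)=\int_{\mathsf I}b_1(t,v_*)\,\big((V_n-K_\delta)*\varrho_t\big)(y_*+tv_*)\dd t .
\]
The Fourier coefficients of $\varrho_t$ are $\hat\varrho_t(k)=\int\hat g(k,v)e^{-2\mathrm i\pi tk\cdot v}\dd v$, where $\pi$ denotes the usual constant. For $k\ne0$, apply Plancherel's theorem in the direction of $k$ and the Cauchy--Schwarz inequality in the orthogonal directions. This gives
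\[
\int_\R|\hat\varrho_t(k)|^2\dd t\le\frac{(2R)^{d-1}}{|k|}\int|\hat g(k,v)|^2\dd v .
\]
Moreover $|\hat V_n(k)-\hat K_\delta(k)|^2\le C\min\{1,|k|(\eps_n+\delta)\}^2\le C|k|(\eps_n+\delta)$. Summing over $k$, we obtain $\|U^*\phi\|^2_{L^2(\gamma)}\le C(\eps_n+\delta)\|g\|_{L^2}^2$.
\end{proof}

The next lemma adapts the smoothing and truncation arguments of the homogeneous theory \cite{BBBO,BBBC}. Convolution in velocity is replaced by an average over Galilean transformations.

\begin{lemma}\label{lem:approx}
Let $(f,q)$ be admissible, with $f\in\Rc$ and $\Ic(f,q)<\infty$. There are bounded admissible pairs $(f^k,q^k)$ such that $f^k\to f$ in $C([0,T];L^1(E))$ and $\limsup_k\Ic(f^k,q^k)\le\Ic(f,q)$.
\end{lemma}

\begin{proof}
Write $q=\alpha Bff_*$ and $\Upsilon:=1+|v|^2+|v_*|^2+\log^+f+\log^+f_*$. For small $\kappa>0$, condition \eqref{eq:class} gives $\int Bff_*e^{\kappa\Upsilon}<\infty$. Since $\kappa\alpha\Upsilon\le\ell(\alpha)+e^{\kappa\Upsilon}$ and $\alpha\log^+\alpha\le\ell(\alpha)+\alpha$, we get
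\begin{equation}\label{eq:integr}
\int_{\Xc}q\,(\Upsilon+\log^+\alpha)<\infty .
\end{equation}
In particular, energy is conserved. This also holds for all the pairs constructed below.

\step{1}{smoothing} Let $k_\delta(y,u)$ be a product of two smooth probability densities supported in balls of radius $\delta$. For a function $g$ on $\Xc$, put
\[
g^\delta(t,x,v,v_*,\omega):=\int g(t,x-y-tu,v-u,v_*-u,\omega)\,k_\delta(y,u)\dd y\dd u .
\]
The collision rule and the measure $\mathsf m:=B\dd t\dd x\dd v\dd v_*\dd\omega$ are Galilean invariant. So $(f^\delta,q^\delta)$ is admissible, with $(f^\delta_t)^\#=f_t^\#*k_\delta$, and $f^\delta\to f$ in $C([0,T];L^1(E))$.

Jensen's inequality gives $\int f^\delta_0\log f^\delta_0\le\int f_0\log f_0$. Also $f^\delta_0\to f_0$ in $L^1(\langle v\rangle^2)$, and $|\log\pi|\le C\langle v\rangle^2$. Hence $\limsup_\delta H(f^\delta_0|\pi)\le H(f_0|\pi)$.

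Let $g:=\alpha ff_*$, so that $q^\delta=Bg^\delta$. The function $(a,b)\mapsto a\log^+(a/b)$ is jointly convex. Using Jensen's inequality and the identity $\frac g{ff_*}=\frac gf\cdot\frac g{f_*}\cdot\frac1g$ for the smoothed functions, we find
\[
0\le\Theta(g^\delta,f^\delta f^\delta_*)\le\Big(g\log^+\frac gf\Big)^\delta+\Big(g\log^+\frac g{f_*}\Big)^\delta+g^\delta\log^-g^\delta+f^\delta f^\delta_* .
\]
Each term on the right converges in $L^1(\mathsf m)$ to the same expression without $\delta$. For the first two, this follows from \eqref{eq:integr}. For the third, use \eqref{eq:integr} and the bound $a\log^-a\le a\theta+Ce^{-\theta/2}$ with $\theta=|v|^2+|v_*|^2$. For the fourth, use that $f^\delta\to f$ in $L^2([0,T]\times\T^d;L^1(\langle v\rangle\dd v))$, by \eqref{eq:class}.

All four limits vanish on $\{ff_*=0\}$, and $\Theta(a,b)$ is continuous where $b>0$. By dominated convergence along subsequences, $\int\Theta(q^\delta,Bf^\delta f^\delta_*)\to\int\Theta(q,Bff_*)$.

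Finally, the function $F:=f_0+\int_0^T(\Gs q)^\#_t\dd t$ belongs to $L^1(\langle v\rangle^2)$. Its analogue for the smoothed pair is $F*k_\delta$. This is dominated by a bounded function $\varphi(v)$ with $\int\varphi\langle v\rangle^2\dd v<\infty$. We may therefore assume from now on that $F\le\varphi$ for such a function $\varphi$. Then $f\le\varphi$, and $q$ and $q\log\alpha$ are integrable.

\step{2}{truncation} Let $q_R:=q\,\1_{\{\alpha\le R,\ |v|^2+|v_*|^2\le R^2\}}$ and $\check q:=q-q_R$. Define $f_R$ by
\[
(f_{R,t})^\#:=\1_{\{|v|\le R\}}\Big(f^\#_t+\int_0^t(\Ls\check q)^\#_s\dd s+\int_t^T(\Gs\check q)^\#_s\dd s\Big).
\]
The pair $(f_R,q_R)$ satisfies \eqref{eq:balance}, and $f\1_{\{|v|\le R\}}\le f_R\le\varphi$. As $R\to\infty$ we have $\|\check q\|\to0$, so $f_R\to f$ in $C([0,T];L^1(E))$. The mass $m_R$ of $f_R$ is constant in time and tends to $1$. Thus $(f_R/m_R,q_R/m_R)$ is a bounded admissible pair.

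Its initial entropy converges to $H(f_0|\pi)$ by dominated convergence. Since $f_Rf_{R*}\ge ff_*$ on $\{q_R>0\}$,
\[
\int\Theta\Big(\frac{q_R}{m_R},\frac{Bf_Rf_{R*}}{m_R^2}\Big)\le\frac1{m_R}\int q_R(\log\alpha+\log m_R-1)+\frac1{m_R^2}\int Bf_Rf_{R*} .
\]
By dominated convergence, the right side tends to $\int\Theta(q,Bff_*)$. A diagonal choice of $\delta$ and $R$ completes the proof.
\end{proof}

The last lemma is a version of the weak--strong uniqueness argument of Lions \cite{Lions}.

\begin{lemma}\label{lem:weakstrong}
Let $\fb$ be as in Corollary \ref{cor:conc}. If $(f,q)$ is admissible and $\Ic(f,q)=0$, then $f=\fb$.
\end{lemma}

\begin{proof}
We have $f_0=\pi$, $q=Bff_*$ and $\Ec(f_t)\le\Ec(\pi)$. Put $Q(g):=(\Gs-\Ls)(Bgg_*)$, $g:=f\wedge\fb$ and $w:=\fb-g$. Considering the sets $\{w>0\}$ and $\{w=0\}$ separately, we find along almost every line
\[
\partial_tw^\#\le\Big(Q(\fb)-Q(g)+\fb\int\Bb(v-v_*)\,|f_*-\fb_*|\dd v_*\Big)^\# .
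\]
Let $b(t):=\|\int\fb_t\langle v\rangle^3\dd v\|_{L^\infty}$, which is integrable. The gain and loss terms of $Q(\fb)$ and $Q(g)$ are then integrable against $\langle v\rangle^2$. So $Q(\fb)$ and $Q(g)$ have zero integral against $\langle v\rangle^2$, and $\fb$ conserves energy. It follows that $\|\langle v\rangle^2(f_t-\fb_t)\|\le2\|\langle v\rangle^2w_t\|$ and
\[
\|\langle v\rangle^2w_t\|\le C\int_0^tb(s)\,\|\langle v\rangle^2w_s\|\dd s .
\]
Gronwall's lemma gives $w=0$, hence $f=\fb$.
\end{proof}

\end{document}
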